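# The compressible Euler limit of the Boltzmann and Landau equations for arbitrary smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the compressible Euler limit for the hard-sphere Boltzmann equation and the Landau–Coulomb equation on $\mathbb T^3$, for every smooth, rapidly decaying, nonnegative datum with positive density. The datum may be arbitrarily far from local equilibrium. For small Knudsen number, a classical solution exists on any compact time interval on which the Euler solution is smooth, and the Hilbert–Grad expansion holds to all orders. We deduce global classical solutions for a class of data with arbitrarily large relative entropy.

## 1. Introduction

Consider, for $x\in\mathbb T^3$ and $v\in\mathbb R^3$,
$$\partial_tF+v\cdot\nabla_xF=\varepsilon^{-1}Q(F,F),\qquad F|_{t=0}=F^{\rm in},\tag{1.1}$$
with one of the following collision operators.

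**(HS) Hard spheres.** Here $Q(f,g)=Q^+(f,g)-\nu_fg$, where
$$Q^+(f,g)=\iint|v-v_*|\,f(v_*')g(v')\,d\omega\,dv_*,\qquad \nu_f=|\cdot|*f .$$
The measure $d\omega$ is the uniform probability on $\mathbb S^2$, and $v',v_*'=\frac12(v+v_*\pm|v-v_*|\omega)$.

**(LC) Landau–Coulomb.** Here $Q(f,g)=\nabla_v\cdot(A_f\nabla_vg-b_fg)$, where
$$A_f=\frac{|z|^2I-z\otimes z}{|z|^3}*f,\qquad b_f=\operatorname{div}A_f=-\frac{2z}{|z|^3}*f,\qquad \operatorname{div}b_f=-8\pi f.$$

Let $\mathcal S$ be the Schwartz space on $\mathbb R^3_v$. The datum is independent of $\varepsilon$, and we assume only
$$F^{\rm in}\in C^\infty(\mathbb T^3;\mathcal S),\qquad F^{\rm in}\ge0,\qquad \int F^{\rm in}(x,v)\,dv>0\ \text{ for all }x.\tag{1.2}$$

Put $\phi=(1,v,|v|^2/2)$, $\mathbf mf=\int\phi f\,dv$ and $\mathbf jf=\int v\otimes\phi\,f\,dv$. Let $M[U]$ be the Maxwellian with moments $U$, let $M'[U]$ be its differential in $U$, and let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. The compressible Euler system is
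$$\partial_tU+\operatorname{div}_x\mathbf jM[U]=0,\qquad U|_{t=0}=\mathbf mF^{\rm in}.\tag{1.3}$$

We write $H^s_k$ for the Sobolev space in $(x,v)$ with weight $\langle v\rangle^k$. Uniqueness refers to the energy class $\mathcal X$ defined in §3.

### Results

**Theorem 1.** *Assume (HS) or (LC), and (1.2). Let $U$ be a smooth solution of (1.3) on $[0,T]$ with positive density and temperature, and let $k\ge10$. For all sufficiently small $\varepsilon$, (1.1) has a unique solution $F^\varepsilon$ on $[0,T]$. It is nonnegative and classical, and it lies in $C([0,T];H^s_k)$ for every $s$.*

*There are profiles $F_n(t,x,v)$ and $G_n(\tau,x,v)$, independent of $\varepsilon$, such that for all $N,s$, as $\varepsilon\to0$,*
$$\sup_{0\le t\le T}\Big\|F^\varepsilon(t)-\sum_{n=0}^N\varepsilon^n\big(F_n(t)+G_n(t/\varepsilon)\big)\Big\|_{H^s_k}=O(\varepsilon^{N+1}).\tag{1.4}$$
*Here $F_0=M[U]$, $\mathbf mG_0=0$, and each $G_n$ decays faster than every power of $\tau$ in $C^\infty(\mathbb T^3;\mathcal S)$. In particular, for every $n$,*
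$$\|F^\varepsilon(t)-M[U(t)]\|_{H^s_k}\lesssim\varepsilon+(1+t/\varepsilon)^{-n},\qquad \sup_{[0,T]}\|\mathbf mF^\varepsilon-U\|_{H^s}\lesssim\varepsilon .$$

Thus, as $\varepsilon\to0$, neither kinetic equation can form a singularity before the Euler system does.

The leading layer is $G_0=H-M[U(0)]$, where $H$ solves the spatially homogeneous equation with $x$ as a parameter:
$$\partial_\tau H=Q(H,H),\qquad H(0,x,\cdot)=F^{\rm in}(x,\cdot).\tag{1.5}$$
The layer shifts the initial fluid state by $\varepsilon U_1^{\rm in}$, where
$$U_1^{\rm in}=-\operatorname{div}_x\int_0^\infty\mathbf jG_0\,d\tau .$$

**Theorem 2.** *Assume (HS) or (LC), (1.2), $k\ge10$, and $\mathbf mF^{\rm in}(x)=\mathbf m\mu$ for all $x$. Suppose that one of the following holds:*

*(a) $F^{\rm in}$ is independent of $x_3$;*

*(b) $\|U_1^{\rm in}\|_{H^2}\le\delta_0$, where $\delta_0>0$ does not depend on $F^{\rm in}$.*

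*Then, for all sufficiently small $\varepsilon$, the classical solution $F^\varepsilon$ is global, and $F^\varepsilon(t)\to\mu$ in $L^2_{x,v}$ as $t\to\infty$. Condition (b) holds whenever $F^{\rm in}$ is radial in $v$.*

For example, take $F^{\rm in}=\lambda(x)h_0(v)+(1-\lambda(x))h_1(v)$, with any smooth $0\le\lambda\le1$ and any nonnegative radial $h_0,h_1\in\mathcal S$ having the moments of $\mu$. The relative entropy can be arbitrarily large, and $h_0,h_1$ can have disjoint supports. The function $F^\varepsilon/\varepsilon$ then solves the equation with Knudsen number one and datum $F^{\rm in}/\varepsilon$.

### Previous results

The Euler limit is the kinetic-to-fluid step of Hilbert's sixth problem. Hilbert's expansion describes only solutions that are determined by their fluid moments. Grad [Gr] proposed that a general solution joins this class after an initial layer. The rigorous results for smooth flows are as follows.

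* Nishida [Ni] and Ukai–Asano [UA] treated analytic data close to a global Maxwellian, for short times.
* Caflisch [Ca] reached the whole interval of smoothness of the Euler solution, for specially prepared data. He left open the matching of initial layers. See also Guo–Jang–Jiang [GJJ].
* Lachowicz [La] included the initial layer, under a smallness condition on the non-Maxwellian part of the datum.
* For (LC), the limit was proved for well-prepared data by Duan–Yang–Yu [DYY] and Lei–Liu–Xiao–Zhao [LLXZ].
* For non-cutoff Boltzmann kernels, Duan–Li [DL] allowed polynomial tails at distance $O(\varepsilon^{1/2})$ from a local Maxwellian of small amplitude.

The recent implosion constructions for very hard potentials [B+, J+] also stay near local Maxwellians. To my knowledge, Theorem 1 is the first result for either equation with no closeness assumption on the datum.

Global strong solutions on the torus are known near a Maxwellian [Gu, GMM, CM]. For the cutoff Boltzmann equation they are also known near a homogeneous solution [AEP, GMM], for large amplitude with small relative entropy [DHWY], and for well-prepared $O(\varepsilon)$ fluctuations that generate a global Navier–Stokes flow [GT]. For hard spheres in one space dimension, see the recent preprint [1D]. Theorem 2 concerns two- and three-dimensional data outside these classes.

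### Method

In the time $\tau=t/\varepsilon$, equation (1.1) reads
$$DF=Q(F,F),\qquad D=\partial_\tau+\varepsilon v\cdot\nabla_x ,\tag{1.6}$$
so $x$ is a slow variable. We use the strategy of Lu and Zhang [LZ] for compressible Navier–Stokes flows with a slow variable, which builds on Chemin–Gallagher [CG]. One freezes the slow variable and shows that the large solutions of the reduced equation relax, together with their parameter derivatives. The large coefficients in the error equation are then integrable in time.

Here the reduced equation is (1.5). For (LC), its global regularity is the theorem of Guillen and Silvestre [GS]. The main new estimate is Proposition 3.2, which gives linear stability through a layer of arbitrary size up to $\tau=T/\varepsilon$. It uses Caflisch's splitting in its polynomial-weight form [Ca, GMM, DL], with a time-dependent weight between the two components. The estimate loses powers of $\varepsilon$, which a high-order expansion compensates.

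## 2. Collision estimates

Write $\mathcal L_fg=Q(f,g)+Q(g,f)$, so that $\mathbf m\mathcal L_fg=0$. The operator $Q$ commutes with translations and rotations in $v$, and is homogeneous under dilations. In particular, it obeys the Leibniz rule in $v$.

Let $|f|_k=\|\langle v\rangle^kf\|_{L^2_v}$, with inner product $\langle\cdot,\cdot\rangle_k$. Put $|\xi|_v^2=\langle v\rangle^{-3}(|\xi|^2+|v\times\xi|^2)$, and define
$$|f|_{V_k}^2=\begin{cases}|f|_{k+1/2}^2&\text{(HS)},\\ \int\big(|\nabla f|_v^2+\langle v\rangle^{-3}f^2\big)\langle v\rangle^{2k}dv&\text{(LC)},\end{cases}\qquad |f|_{W_k}^2=|f|_{V_k}^2+|f|_k^2 .$$
We abbreviate $V=V_k$ and $W=W_k$. The dual $W'$ is taken with respect to $\langle\cdot,\cdot\rangle_k$.

For any velocity norm $|\cdot|_\bullet$, the corresponding $L^2_x$ norm is $\|\cdot\|_\bullet$ and the $H^2_x$ norm is $[\![\cdot]\!]_\bullet$. Bilinear estimates in $v$ pass to the norms $[\![\cdot]\!]$, because $H^2_x\subset L^\infty_x\cap W^{1,4}_x$.

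A set $\mathcal K\subset\mathcal S$ is *admissible* if it is bounded and its elements are nonnegative, with masses bounded away from zero.

Estimates of the following type are known [GMM, CM]. We prove the versions we need.

**Lemma 2.1.** *Let $k\ge8$. Then*
$$|\langle Q(f,g),h\rangle_k|\lesssim\big(|f|_k|g|_V+|f|_V|g|_k\big)|h|_V.\tag{2.1}$$
*In case (HS) this holds for the gain and loss terms separately. For each admissible $\mathcal K$ there are $c>0$ and $\chi=\Lambda\mathbf 1_{|v|\le\Lambda}$ such that*
$$\langle(\mathcal L_H-\chi)g,g\rangle_k\le-c|g|_V^2\qquad(H\in\mathcal K).\tag{2.2}$$
*In case (LC) we also have*
$$|\langle Q(f,g),h\rangle_k|\lesssim|f|_4|g|_W|h|_V,\tag{2.3}$$
$$\langle Q(f,g),g\rangle_k\le-c|g|_W^2+C|g|_k^2\qquad(f\ge0).\tag{2.4}$$
*The constants in (2.4) depend only on $k$, an upper bound for $|f|_4$, and a lower bound for $\int f$.*

*Proof for (HS).* Put $z=v-v_*$, $Z=\langle v\rangle^{k+1/2}|h|$ and $\kappa=|v'-v_*|/|z|$. The weak form of $Q^+$ is symmetric in $f,g$, and gives
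$$|\langle Q^+(f,g),h\rangle_k|\le\iiint|z|\langle v'\rangle^{k-1/2}|f(v_*)||g(v)|Z(v')\,d\omega\,dv\,dv_*.$$
Under $d\omega$, the variable $\kappa$ has density $2\kappa$ on $[0,1]$. Fix $v_*$ and $\kappa$, and average over the azimuth. By rotation invariance, the image of $dv$ under $v\mapsto v'$ is $\kappa^{-3}dv'$. Cauchy–Schwarz therefore gives, for $m\ge0$,
$$\iint\kappa^m|G(v)|Z(v')\,d\omega\,dv\le\frac{2}{m+1/2}|G|_0|Z|_0.\tag{2.5}$$

We have $|z|\langle v'\rangle^{k-1/2}\lesssim\langle v\rangle^{k+1/2}+\langle v_*\rangle^{k+1/2}$. So (2.5) with $m=0$, and symmetry, prove (2.1) for $Q^+$. For the loss term, use $|\nu_f|\lesssim\langle v\rangle|f|_4$.

Since $\langle v'\rangle\le\kappa\langle v\rangle+2\langle v_*\rangle$, we also have
$$|z|\langle v'\rangle^{k-1/2}\le\kappa^{k-1/2}\langle v\rangle^{k+1/2}+C\langle v_*\rangle^{k+1/2}\langle v\rangle^{k-1/2}.$$
Let $\rho=\int H$. Then $\nu_H\ge\rho\langle v\rangle-C$, and (2.5) yields
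$$\langle2Q^+(H,g)-\nu_Hg,g\rangle_k\le-(1-4/k)\rho|g|_V^2+C|g|_k|g|_V.\tag{2.6}$$
Finally, $|\langle\nu_gH,g\rangle_k|\lesssim|g|_k^2$, and $|g|_k\le\eta|g|_V+|\mathbf 1_{|v|\le C_\eta}g|_k$ for every $\eta>0$. This proves (2.2).

*Proof for (LC).* We have $A_f\xi\cdot\xi=\int|z\times\xi|^2|z|^{-3}f(v_*)\,dv_*$. Split the convolutions at $|z|=\langle v\rangle/2$. In the inner region, $\langle v_*\rangle\ge\langle v\rangle/2$ and $\||z|^{-1}\|_{L^2}\lesssim\langle v\rangle^{1/2}$. In the outer region, use $|z\times\xi|\le|v\times\xi|+|v_*||\xi|$. This gives
$$|A_f\xi\cdot\eta|\lesssim|f|_4|\xi|_v|\eta|_v,\qquad |b_f|\lesssim\langle v\rangle^{-2}|f|_4+\langle v\rangle^{-4}\beta,\tag{2.7}$$
where $\beta=|z|^{-2}*(\langle\cdot\rangle^4|f|)$. The Hardy–Littlewood–Sobolev inequality gives $\|\beta\|_{L^6}\lesssim|f|_4$. Since $\|\langle v\rangle^{k-3/2}g\|_{H^1}\lesssim|g|_{V_k}$, Hölder's inequality and interpolation give, for all $k\ge0$,
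$$|b_fg|_{k+3/2}\lesssim|f|_4\big(|g|_{k-1/2}+|g|_{k-3/2}^{1/2}|g|_{V_k}^{1/2}\big).\tag{2.8}$$
Now (2.3) follows from
$$\langle Q(f,g),h\rangle_k=-\int(A_f\nabla g-b_fg)\cdot\big(\nabla h+2k\langle v\rangle^{-2}vh\big)\langle v\rangle^{2k}dv.$$
It implies (2.1), because $|f|_4\lesssim\min(|f|_k,|f|_V)$.

For $f\ge0$, choose a ball $B_R$ containing half its mass, with $R$ depending only on the stated bounds. Then
$$A_f\xi\cdot\xi\gtrsim\langle v\rangle^{-3}\int_{B_R}|v\times\xi-v_*\times\xi|^2f(v_*)\,dv_*\gtrsim|\xi|_v^2 .$$
The last inequality follows from weak compactness in $L^2(B_R)$, since $|p-v_*\times\xi|>0$ for almost every $v_*$ when $|p|^2+|\xi|^2=1$. Together with (2.7), (2.8) and Young's inequality, this proves (2.4).

Put $\varpi=\langle v\rangle^{2k}$. Integration by parts gives
$$\langle Q(H,g),g\rangle_k=-\int\varpi A_H\nabla g\cdot\nabla g+\int g^2\Big(\tfrac12A_H:\nabla^2\varpi+b_H\cdot\nabla\varpi+4\pi H\varpi\Big).$$
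Uniformly on $\mathcal K$, as $|v|\to\infty$,
$$\operatorname{tr}A_H=\frac{2\rho}{|v|}+O(|v|^{-2}),\quad A_Hv\cdot v=O(|v|^{-1}),\quad b_H\cdot v=-\frac{2\rho}{|v|}+O(|v|^{-2}).$$
So the last bracket equals $\varpi\,(-2k\rho|v|^{-3}+O(|v|^{-4}))$. By (2.3), $|\langle Q(g,H),g\rangle_k|\lesssim|g|_4|g|_V$. Since $|g|_4\le\eta|g|_V+|\mathbf 1_{|v|\le C_\eta}g|_k$, we obtain (2.2). ∎

**Gaussian weights.** For a Maxwellian $M$, set $L_Mf=M^{-1/2}\mathcal L_M(\sqrt Mf)$. Set also
$$L=L_\mu,\qquad\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g),\qquad|f|_*^2=|f|_{V_0}^2+|f|_{-1/2}^2.$$
Let $P$ be the $L^2_v$ projection onto the span of $\phi\sqrt\mu$, and write $f^\perp=f-Pf$. We use the classical facts ([Gr] for (HS), [Gu] for (LC)) that $L$ is symmetric, $LP=0$, and
$$-\langle Lf,f\rangle_0\ge c|f^\perp|_*^2.\tag{2.9}$$
By translation and dilation, uniformly for $M$ in a compact family of Maxwellians,
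$$\langle L_Mf,f\rangle_0\le0,\qquad|f|_{W_0}^2\lesssim-\langle L_Mf,f\rangle_0+|f|_0^2.\tag{2.10}$$

Let $|f|_\flat=|f|_0$ for (HS) and $|f|_\flat=|f|_{-1/2}$ for (LC). In both cases $|f|_\flat\le\min(|f|_0,|f|_*)$, and
$$|\langle\Gamma(f,g),h\rangle_0|\lesssim\big(|f|_\flat|g|_*+|f|_*|g|_\flat\big)|h|_*.\tag{2.11}$$
For (HS), Cauchy–Schwarz bounds the gain term by $(\iint|z|f(v_*)^2g^2)^{1/2}(\iint|z|\mu(v_*)h^2)^{1/2}$, and the loss term is immediate. For (LC), apply (2.7) and (2.8) to
$$\langle\Gamma(f,g),h\rangle_0=-\int\big(A_{\sqrt\mu f}(\nabla g-\tfrac v2g)-b_{\sqrt\mu f}\,g\big)\cdot(\nabla h+\tfrac v2h)\,dv .$$

## 3. Linear theory

On an interval $J=[0,\tau_1]$, let
$$X=C(J;L^2_xL^2_k)\cap L^2(J;L^2_xW),\qquad Y=L^2(J;L^2_xW').$$
Let $\mathcal X,\mathcal Y$ be the same spaces with $H^2_x$ in place of $L^2_x$. By (2.1), uniformly in $J$,
$$\|Q(f,g)\|_{\mathcal Y}\lesssim\|f\|_{\mathcal X}\|g\|_{\mathcal X}.\tag{3.1}$$

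**Lemma 3.1.** *Let $\mathcal A(\tau,x):W\to W'$ be measurable and uniformly bounded, with $\langle\mathcal Au,u\rangle_k\le-c|u|_W^2+C|u|_k^2$. For $S\in Y$ and $u(0)\in L^2_xL^2_k$, the equation $Du=\mathcal Au+S$ has a unique solution in $X$. Every $u\in L^2(J;L^2_xW)$ with $Du\in Y$ belongs to $X$ and satisfies*
$$\frac d{d\tau}\|u\|_k^2=2\int\langle Du,u\rangle_k\,dx.$$
*The same holds for systems whose components have different weights $k\ge0$.*

*Proof.* Let $\Pi_n$ be a smooth cutoff to $|v|\lesssim n$, composed with a Fourier truncation in $x$. These operators commute with $D$ and converge strongly to the identity on $L^2_xW$ and $L^2_xW'$. The usual energy identity applies to $\Pi_nu$ and to $(\Pi_n-\Pi_m)u$. Passing to the limit gives continuity and the identity, and hence uniqueness.

For existence, replace $v\cdot\nabla_x$ by the bounded skew operator $\Pi_nv\cdot\nabla_x$. Apply J.-L. Lions' theorem and take a weak limit. ∎

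**Proposition 3.2 (stability through a large layer).** *Let $k\ge8$, $0\le\varepsilon\le1$ and $\varepsilon\tau_1\le T$. Put $M=M[U(\varepsilon\tau,x)]$ and $\psi(\tau)=\varepsilon+(1+\tau)^{-2}$. Suppose that, on $J\times\mathbb T^3$,*
$$|\Phi-M|_W\le C_0\psi,\qquad\langle(\mathcal L_\Phi-\chi)g,g\rangle_k\le-c_0|g|_V^2+C_0\psi|g|_k^2\quad(g\in W).\tag{3.2}$$
*Then the solution of $Du=\mathcal L_\Phi u+S$ satisfies*
$$\|u\|_X\le C(1+\tau_1)^3\big(\|u(0)\|_k+\|S\|_Y\big),\tag{3.3}$$
*with $C$ independent of $\varepsilon$ and $\tau_1$. For $\varepsilon=0$ this also holds for functions independent of $x$, uniformly for $M$ in a compact family of Maxwellians.*

*Proof.* Solve the system
$$\begin{aligned}Dg&=(\mathcal L_\Phi-\chi)g+\mathcal L_{\Phi-M}(\sqrt Mf)-(D\sqrt M)f+S,&g(0)&=u(0),\\ Df&=L_Mf+M^{-1/2}\chi g,&f(0)&=0.\end{aligned}$$
Lemma 3.1 applies with the norm $|g|_k^2+K|f|_0^2$, for $K$ large. By uniqueness, $u=g+\sqrt Mf$.

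We have $|D\sqrt M|\lesssim\varepsilon\langle v\rangle^3\sqrt M$, and the Gaussian absorbs every polynomial weight. Hence, by (2.1), the two terms containing $f$ in the first equation contribute at most $C\psi\|f\|_{W_0}\|g\|_V$ to its energy identity. Let $\mathsf d=-\int\langle L_Mf,f\rangle_0\,dx\ge0$. Using (2.10), Young's inequality and the compact support of $\chi$, we get
$$\frac d{d\tau}\|g\|_k^2+c_0\|g\|_V^2\le C\psi\|g\|_k^2+C\psi^2\big(\mathsf d+\|f\|_0^2\big)+C\psi^{-1}\|S\|_{W'}^2,$$
$$\frac d{d\tau}\|f\|_0^2+2\mathsf d\le C\|g\|_V\|f\|_0 .$$

Set $E=\|g\|_k^2+K\psi\|f\|_0^2$. Note that $\psi'\le0$, $\psi\le2$, and
$$CK\psi\|g\|_V\|f\|_0\le\tfrac{c_0}2\|g\|_V^2+C_K\psi^2\|f\|_0^2.$$
For $K$ large it follows that
$$E'+\tfrac{c_0}2\|g\|_V^2+\psi\mathsf d\le C\psi E+C\psi^{-1}\|S\|_{W'}^2.$$
Since $\int_J\psi\le T+1$ and $\psi^{-1}\le(1+\tau_1)^2$, Gronwall's lemma gives
$$\sup_JE+\int_J\big(\|g\|_V^2+\psi\mathsf d\big)\lesssim\|u(0)\|_k^2+(1+\tau_1)^2\|S\|_Y^2.$$
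By (2.10), $\|u\|_X^2$ is at most $C(1+\tau_1)^3$ times the left side. ∎

**Lemma 3.3 (uniqueness, smoothness and sign).** *Let $k\ge8$. Let $\Phi(\tau,x)$ take values in an admissible set, be measurable in $\tau$, and be bounded in $C^2(\mathbb T^3;\mathcal S)$. There is $\delta>0$, depending only on $k$, this set and these bounds, with the following property.*

*Suppose $F\in\mathcal X$ solves (1.6), its datum satisfies (1.2), and $\sup_J[\![F-\Phi]\!]_k\le\delta$. Then $F$ is the only solution in $\mathcal X$ with that datum, $F\ge0$, and $\partial_{x,v}^\gamma F\in\mathcal X$ for all $\gamma$.*

*Proof.* Put $R=F-\Phi$. Use the equivalent norm $\sum_{|\alpha|\le2}\lambda^{|\alpha|}\|\partial_x^\alpha u\|_k^2$, with $\lambda$ small enough to absorb the terms in which derivatives fall on $\Phi$. For $\delta$ small, (2.1) and (2.2) bound the quadratic form of $\mathcal L_F$ in this norm by
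$$-c[\![u]\!]_W^2+C\big(1+[\![R]\!]_V^2\big)[\![u]\!]_k^2.$$
Hence every $u\in\mathcal X$ with $Du=\mathcal L_Fu+S$ satisfies, on each initial subinterval of $J$,
$$\|u\|_{\mathcal X}\le C_F\big([\![u(0)]\!]_k+\|S\|_{\mathcal Y}\big).\tag{3.4}$$

*Uniqueness.* If $F+u$ is another solution, then $\|u\|_{\mathcal X(0,\tau)}\lesssim\|u\|_{\mathcal X(0,\tau)}^2$. The left side is continuous in $\tau$ and vanishes at $0$, so $u=0$.

*Smoothness.* For $\gamma\neq0$, the differentiated equation is
$$(D-\mathcal L_F)\partial^\gamma F=[D,\partial^\gamma]F+\sum_{0<\gamma'<\gamma}\binom\gamma{\gamma'}Q(\partial^{\gamma'}F,\partial^{\gamma-\gamma'}F).$$
The commutator involves derivatives of the same total order with one fewer $v$-derivative. Induct first on $|\gamma|$ and then on the number of $v$-derivatives. By (3.1), the right side lies in $\mathcal Y$, and (3.4) applies.

To justify this, take the last derivative as a difference quotient with step $h$. When $|\gamma|=1$, this creates the extra term $Q(F(\cdot+h)-F,u)$, where $u$ is the quotient. It is absorbed, because $\|F(\cdot+h)-F\|_{\mathcal X}\to0$.

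*Sign.* Let $F_\pm=\max(\pm F,0)$. For (LC),
$$-\langle Q(F,F),F_-\rangle_k=\langle Q(\Phi+R,F_-),F_-\rangle_k.$$
For (HS), since $F_+\le\Phi+|R|$,
$$-\langle Q(F,F),F_-\rangle_k\le\langle2Q^+(\Phi+|R|,F_-)-\nu_{\Phi+R}F_-,F_-\rangle_k.$$
By (2.4) or (2.6), together with (2.1), both are at most $C(1+[\![R]\!]_V^2)|F_-|_k^2$. Integrate $DF_-^2=-2F_-Q(F,F)$ against $\langle v\rangle^{2k}$. Gronwall's lemma gives $F_-=0$. ∎

## 4. The homogeneous equation with a parameter

Consider continuous functions of $\tau\ge0$ with values in $\mathcal S$ or in $C^\infty(\mathbb T^3;\mathcal S)$. We call such a function *tempered* if each seminorm is $O(\tau^n)$ for some $n$. We call it *rapidly decaying* if each seminorm is $O(\tau^{-n})$ for every $n$, written $O(\tau^{-\infty})$. Interpolation gives:

**(I)** A tempered function whose $L^\infty_xL^1_v$ norm is $O(\tau^{-\infty})$ is rapidly decaying.

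We use the following published results on $\partial_\tau H=Q(H,H)$, $H(0)=f_0\geq0$. Their constants are uniform for $f_0$ in an admissible set, on which the mass, mean velocity and temperature stay in a compact range.

* **(HS).** There is a global nonnegative conservative solution. Each weighted Sobolev norm is bounded uniformly in time in terms of weighted Sobolev norms of $f_0$ [MV, §4]. Also $\|H-M[\mathbf mf_0]\|_{L^1}\le Ce^{-c\tau}$, with constants controlled by the mass, energy and $L^2$ norm of $f_0$ [Mo].
* **(LC), existence.** If $f_0$ is bounded by a Maxwellian, there is a global classical solution. It is positive and Schwartz for $\tau>0$, and its Fisher information is nonincreasing [GS, Theorem 1.2]. The Fisher information is bounded by a weighted $H^2$ norm (Toscani–Villani; see [GS, §2]). Solutions in $L^\infty_\tau L^1(\langle v\rangle^2dv)\cap L^1_\tau L^\infty_v$ are unique [Fo].
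* **(LC), large time.** If all moments of $f_0$ are finite, each moment grows at most linearly in time, and the relative entropy is $O(\tau^{-\infty})$. The constants depend on the initial entropy and moments [CDH, Theorem 2 and the moment estimates there].

**Proposition 4.1.** *Let $\mathcal K$ be admissible. For each $f_0\in\mathcal K$ there is a unique nonnegative solution $H\in C^1([0,\infty);\mathcal S)$. The difference $H-M[\mathbf mf_0]$ is rapidly decaying, uniformly on $\mathcal K$. In particular, the values of all these solutions form an admissible set.*

*Proof.* The difference of two solutions satisfies
$$\partial_\tau(H_1-H_2)=\mathcal L_{(H_1+H_2)/2}(H_1-H_2),\tag{4.1}$$
so uniqueness follows from (2.2). For (HS), the rest follows from the cited results and (I).

For (LC), it suffices to prove uniform bounds for compactly supported data. The general case then follows by truncation and the Arzelà–Ascoli theorem.

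First, the solution of [GS] is continuous in $\mathcal S$ at $\tau=0$. Indeed, for each $k$, Lemma 3.1 and (3.1) solve
$$\partial_\tau R=\mathcal L_{f_0}R+Q(f_0,f_0)+Q(R,R),\qquad R(0)=0,$$
by contraction on a short interval. By Lemma 3.3, $f_0+R$ is smooth and nonnegative. By [Fo], it equals $H$.

The entropy decay and Pinsker's inequality give $\|H-M[\mathbf mf_0]\|_{L^1}=O(\tau^{-\infty})$. Interpolating with the linearly growing moments shows that all moments are bounded. The Fisher information bounds $\|H\|_{L^3}$, by Sobolev's inequality. Hence $\sup_\tau|H|_k<\infty$ for all $k$.

We now show by induction on $|\beta|$ that, for all $k\ge8$,
$$\sup_\tau\Big(|\partial_v^\beta H(\tau)|_k^2+\int_\tau^{\tau+1}|\partial_v^\beta H|_{W_k}^2\Big)\le C_{\beta,k}.$$
For $\beta=0$ this follows from (2.4). For $\beta\ne0$, put $y=|\partial^\beta H|_k^2$. By (2.3) and (2.4),
$$y'+c|\partial^\beta H|_W^2\le C(1+|H|_W^2)\,y+C\sum_{0<\alpha<\beta}|\partial^\alpha H|_4^2|\partial^{\beta-\alpha}H|_W^2.$$
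Since $|\nabla g|_k\lesssim|g|_{W_{k+2}}$, the induction hypothesis bounds $\int_\tau^{\tau+1}y$. The uniform Gronwall lemma closes the induction. Now apply (I). ∎

We next derive linear decay from this nonlinear decay.

**Lemma 4.2.** *Let $H$ be as above, let $u(0)\in\mathcal S$, and let*
$$\partial_\tau u=\mathcal L_Hu+S.\tag{4.2}$$
*If $S$ is tempered, so is $u$. If $S$ is rapidly decaying and $\mathbf mu(0)+\int_0^\infty\mathbf mS\,d\tau=0$, then $u$ is rapidly decaying. The bounds are uniform for $f_0\in\mathcal K$ and for data with uniform bounds.*

*Proof.* Proposition 3.2 applies with $\varepsilon=0$ and $\Phi=H$, for every $k\ge8$. Differentiating in $v$ produces sources $\mathcal L_{\partial^{\beta-\alpha}H}\partial^\alpha u$ with $\alpha<\beta$. The first assertion follows by induction.

Write $M'=M'[\mathbf mf_0]$. We claim that if $S=0$ and $u(0)=w$, then $u-M'\mathbf mw$ is rapidly decaying, uniformly for $w$ in bounded subsets of $\mathcal S$. Such a subset is dominated pointwise by a single Schwartz function, so by linearity we may assume $w\ge0$.

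Let $H_\delta$ be the nonlinear solution with datum $f_0+\delta w$, where $0<\delta\le1$. These data form an admissible set. The difference $d=H_\delta-H$ solves $\partial_\tau d=\mathcal L_Hd+Q(d,d)$. If $\delta(1+\tau_1)^6$ is small, then (3.1), (3.3) and a continuity argument give, on $[0,\tau_1]$,
$$\|d\|_X\lesssim\delta(1+\tau_1)^3,\qquad\|d-\delta u\|_X\lesssim\delta^2(1+\tau_1)^9.$$
On the other hand, Proposition 4.1 gives $d(\tau_1)=\delta M'\mathbf mw+O(\delta^2)+O(\tau_1^{-\infty})$, uniformly in $\delta$. Therefore
$$|u(\tau_1)-M'\mathbf mw|_k\lesssim\delta(1+\tau_1)^9+\delta^{-1}O(\tau_1^{-\infty}).$$
Choose $\delta=(1+\tau_1)^{-n}$ with $n$ arbitrarily large, and apply (I). This proves the claim.

The claim holds uniformly with respect to the starting time, because the values of $H$ form an admissible set. For rapidly decaying $S$, Duhamel's formula thus gives
$$u(\tau)=M'\Big(\mathbf mu(0)+\int_0^\tau\mathbf mS\Big)+O(\tau^{-\infty})\quad\text{in }\mathcal S.$$
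The second assertion follows. ∎

Taking $H=M$ constant, we obtain a continuous right inverse
$$\mathcal L_M^{-1}=-\int_0^\infty e^{\tau\mathcal L_M}d\tau$$
of $\mathcal L_M$ on $\{w\in\mathcal S:\mathbf mw=0\}$. Up to a scalar factor, it is conjugate to $\mathcal L_\mu^{-1}$ by an affine change of $v$. It therefore depends smoothly on the parameters of $M$.

**Lemma 4.3.** *Let $H$ solve (1.5). Then $G_0=H-M[U(0)]$ is rapidly decaying in $C^\infty(\mathbb T^3;\mathcal S)$. Lemma 4.2 holds with $C^\infty(\mathbb T^3;\mathcal S)$ in place of $\mathcal S$.*

*Proof.* The set $\{F^{\rm in}(x,\cdot):x\in\mathbb T^3\}$ is admissible. On bounded time intervals, Lemmas 2.1 and 3.1 show that $\partial_\tau u=\mathcal L_\Phi u+S$ is well posed in $\mathcal S$, uniformly for $\Phi$ with values in an admissible set.

Apply this to (4.1) at two nearby values of $x$. It follows that $H$ is Lipschitz in $x$, and that its difference quotients converge to a solution of (4.2) with $S=0$. In the same way, solutions of (4.2) are $C^m$ in $x$ whenever $H$ and the data are. By induction, $H$ and $u$ are smooth in $x$.

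Each $x$-derivative of $H$ or $u$ solves (4.2), with a source built from derivatives already estimated. By Lemma 4.2 and induction, all of them are tempered, uniformly in $x$. The undifferentiated functions $G_0$ and $u$ decay uniformly in $x$, so (I) completes the proof. ∎

## 5. Proof of Theorem 1

### The profiles

We follow the matching scheme of Grad [Gr]. Set $F_0=M=M[U]$, and take $G_0$ from Lemma 4.3. For $n\ge1$ we require
$$\mathcal L_MF_n=(\partial_t+v\cdot\nabla_x)F_{n-1}-\sum_{i=1}^{n-1}Q(F_i,F_{n-i}),\qquad\mathbf m(\partial_t+v\cdot\nabla_x)F_n=0.\tag{5.1}$$
For $n=0$, the second condition is (1.3). Define the polynomials
$$\tilde F_n(\tau)=\sum_{j=0}^n\frac{\tau^j}{j!}\partial_t^jF_{n-j}(0).$$
For the layer we require
$$\partial_\tau G_n=\mathcal L_HG_n+S_n,\qquad G_n(0)=-F_n(0),\tag{5.2}$$
where
$$S_n=-v\cdot\nabla_xG_{n-1}+\sum_{i=1}^{n-1}Q(G_i,G_{n-i})+\sum_{i=1}^n\mathcal L_{\tilde F_i}G_{n-i}.$$

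Suppose that the profiles of index less than $n$ have been constructed, with $F_i\in C^\infty([0,T]\times\mathbb T^3;\mathcal S)$ and $G_i$ rapidly decaying. The right side of the first equation in (5.1) has zero moments. Let $F_n^\circ$ be its image under $\mathcal L_M^{-1}$, and put $F_n=F_n^\circ+M'[U]U_n$.

Since $\mathcal L_MM'[U]=0$, conditions (5.1) reduce to
$$\partial_tU_n+\operatorname{div}_x\big(\mathbf jM'[U]U_n\big)=-\operatorname{div}_x\mathbf jF_n^\circ.$$
This is the linearized Euler system, which is symmetrizable hyperbolic. It has a smooth solution on $[0,T]$ with datum
$$U_n(0)=-\operatorname{div}_x\int_0^\infty\mathbf jG_{n-1}\,d\tau .$$
The source $S_n$ is rapidly decaying, and $\mathbf mS_n=-\operatorname{div}_x\mathbf jG_{n-1}$. Our choice of $U_n(0)$ therefore gives $\mathbf mG_n(0)+\int_0^\infty\mathbf mS_n=0$. By Lemma 4.3, $G_n$ is rapidly decaying. This completes the induction.

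### The residual

Fix $N$, let $J=[0,T/\varepsilon]$, and put
$$F^o=\sum_{n\le N}\varepsilon^nF_n(\varepsilon\tau),\quad\tilde F=\sum_{n\le N}\varepsilon^n\tilde F_n,\quad G=\sum_{n\le N}\varepsilon^nG_n,\quad\Phi=F^o+G.$$
Then $\Phi(0)=F^{\rm in}$ exactly. The residual $\mathcal E=D\Phi-Q(\Phi,\Phi)$ equals
$$\big[DF^o-Q(F^o,F^o)\big]+\big[DG-Q(G,G)-\mathcal L_{\tilde F}G\big]-\mathcal L_{F^o-\tilde F}\,G .$$
By (1.5), (5.1) and (5.2), all terms of order at most $N$ cancel in the two brackets. Taylor's formula gives $F^o-\tilde F=O(\varepsilon^{N+1}(1+\tau)^{N+1})$, and $G$ is rapidly decaying. Hence $\mathcal E=O(\varepsilon^{N+1})$ in $C^\infty(\mathbb T^3;\mathcal S)$, uniformly on $J$. In particular,
$$\|\partial^\gamma\mathcal E\|_{\mathcal Y}\lesssim\varepsilon^N\quad\text{for every }\gamma.$$

### The remainder

We check (3.2). The bound $|\Phi-M|_W\lesssim\psi$ is clear. The values of $H$ and $M$ together form an admissible set; take $\chi$ from (2.2) for this set. By (2.1), perturbing the background by $h$ changes the quadratic form by at most $C|h|_W(|g|_V^2+|g|_k^2)$. Moreover, in $C^\infty(\mathbb T^3;\mathcal S)$,
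$$\Phi-M=O(\varepsilon+\tau_0^{-2})\ \text{ for }\tau\ge\tau_0,\qquad\Phi-H=O(\varepsilon(1+\tau_0))\ \text{ for }\tau\le\tau_0.\tag{5.3}$$
Choose $\tau_0$ large and then $\varepsilon$ small. Comparing $\Phi$ with $M$ in the first range and with $H$ in the second proves (3.2).

Apply Proposition 3.2 to $u$, $\partial_xu$ and $\partial_x^2u$ in turn, using difference quotients. Treat the terms with derivatives on $\Phi$ as sources. The solution of $Du=\mathcal L_\Phi u+S$, $u(0)=0$, then satisfies
$$\|u\|_{\mathcal X}\le C\varepsilon^{-9}\|S\|_{\mathcal Y}.\tag{5.4}$$

The function $F^\varepsilon=\Phi+R$ solves (1.6) with datum $F^{\rm in}$ if
$$DR=\mathcal L_\Phi R+Q(R,R)-\mathcal E,\qquad R(0)=0.$$
Take $N\ge19$. By (3.1) and (5.4), the associated map preserves a ball of radius $O(\varepsilon^{N-9})$ in $\mathcal X$, and has Lipschitz constant $O(\varepsilon^{N-18})$ there. For small $\varepsilon$ it has a fixed point.

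By (5.3), Lemma 3.3 applies with comparison function $H$ for $\tau\le\tau_0$ and $M$ for $\tau>\tau_0$, provided $\tau_0$ was chosen large enough. So $F^\varepsilon$ is unique, nonnegative and smooth in $(x,v)$. The equation then shows that it is $C^1$ in time. By uniqueness, it does not depend on $N$.

Finally, differentiate the equation for $R$. For $\gamma\ne0$, the function $(D-\mathcal L_\Phi)\partial^\gamma R$ is a linear combination of
$$\mathcal L_R\partial^\gamma R,\qquad\partial^\gamma\mathcal E,\qquad[D,\partial^\gamma]R,$$
$$\mathcal L_{\partial^{\gamma-\gamma'}\Phi}\partial^{\gamma'}R\quad(\gamma'<\gamma),\qquad Q(\partial^{\gamma'}R,\partial^{\gamma-\gamma'}R)\quad(0<\gamma'<\gamma).$$
The first term is absorbed in (5.4). Induct in the same order as in Lemma 3.3. For $N$ large depending on $\gamma$, this gives $\|\partial^\gamma R\|_{\mathcal X}\lesssim\varepsilon^{N-m_\gamma}$, with $m_\gamma$ independent of $N$.

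To obtain (1.4), use an expansion of sufficiently high order and discard the extra profiles. ∎

## 6. Proof of Theorem 2

If $F^{\rm in}$ is radial in $v$, then so is $G_0$, by uniqueness. A radial function with $\mathbf mG_0=0$ has $\mathbf jG_0=0$. Hence $U_1^{\rm in}=0$, which proves the last assertion.

### Restarting after the layer

Apply Theorem 1 with $U\equiv\mathbf m\mu$ and $T=1$. Then $F_1=M'[\mathbf m\mu]U_1$, where $U_1$ solves the acoustic system, and
$$F^\varepsilon(1)=\mu+\varepsilon F_1(1)+\varepsilon^2F_2(1)+O(\varepsilon^3).$$
Put $\sigma=\varepsilon(t-1)$ and $\mathsf D=\partial_\sigma+\varepsilon^{-1}v\cdot\nabla_x$. Take $\chi$ from (2.2) with $\mathcal K=\{\mu\}$. We continue the solution as $F=\mu+\varepsilon\sqrt\mu f+\varepsilon^2g$, where
$$\begin{aligned}\mathsf Dg&=\varepsilon^{-2}(\mathcal L_\mu-\chi)g+\varepsilon^{-1}\mathcal L_{\sqrt\mu f}\,g+Q(g,g),\\ \mathsf Df&=\varepsilon^{-2}Lf+\varepsilon^{-1}\Gamma(f,f)+S,\qquad S=\varepsilon^{-1}\mu^{-1/2}\chi g.\end{aligned}\tag{6.1}$$
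Choose $f(0)=\mu^{-1/2}\big(F_1(1)+\varepsilon\mathbf 1_{\mu\ge\varepsilon}F_2(1)\big)$, and put the rest of $F^\varepsilon(1)$ into $g(0)$. As $\varepsilon\to0$,
$$[\![f(0)]\!]_0\le\alpha+o(1),\qquad[\![g(0)]\!]_k=o(1),\qquad\alpha=C\|U_1^{\rm in}\|_{H^2},$$
where $C$ is an absolute constant.

In the time $\tau$, the pair $(\varepsilon f,\varepsilon^2g)$ solves a system whose collision terms do not depend on $\varepsilon$. By Lemma 3.1, (2.1) and (2.11), this system can be solved by contraction on a $\tau$-interval of length one whenever the pair is small in $H^2_x$. So it suffices to prove an a priori bound.

Let $p=Pf$ and $r=\varepsilon^{-1}f^\perp$. Define
$$\mathcal N(\sigma_1)=\sup_{[0,\sigma_1]}\big([\![f]\!]_0^2+[\![g]\!]_k^2\big)+\int_0^{\sigma_1}\big([\![p]\!]_0^2+[\![r]\!]_*^2+\varepsilon^{-2}[\![g]\!]_V^2\big)d\sigma .$$
Assume $\mathcal N(\sigma_1)\le B$. We shall prove
$$\mathcal N(\sigma_1)\le B_0+o(1),\tag{6.2}$$
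with $B_0$ independent of $B$ and $\sigma_1$.

Below, $o(1)$ tends to zero with $\varepsilon$ for fixed $B$, uniformly in $\sigma_1$. The constants $c,C$ do not depend on $B$. Time integrals run over $[0,\sigma]$ with $\sigma\le\sigma_1$. We write $\nabla=\nabla_x$, and $(\cdot,\cdot)$ for the $L^2_{x,v}$ pairing.

### Step 1: the polynomial tail

By (2.1) and (2.2),
$$\frac d{d\sigma}[\![g]\!]_k^2+\frac{2c}{\varepsilon^2}[\![g]\!]_V^2\le C\Big(\frac{[\![f]\!]_0}\varepsilon+[\![g]\!]_k\Big)[\![g]\!]_V^2+\frac C\varepsilon[\![f]\!]_*[\![g]\!]_k[\![g]\!]_V.$$
For small $\varepsilon$, the right side is at most $c\varepsilon^{-2}[\![g]\!]_V^2+C[\![f]\!]_*^2[\![g]\!]_k^2$. Since $\int[\![f]\!]_*^2\le CB$, Gronwall's lemma gives
$$\sup[\![g]\!]_k^2+\int\big(\varepsilon^{-2}[\![g]\!]_V^2+[\![S]\!]_0^2\big)=o(1).\tag{6.3}$$
The conservation laws give $\int\mathbf m(\sqrt\mu f+\varepsilon g)\,dx=0$. Thus the spatial mean $\bar p$ of $p$ satisfies $\int|\bar p|_0^2=o(1)$.

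### Step 2: energy and entropy

Let $q=p^2/(2\sqrt\mu)$. The function $\mu\exp(\lambda p/\sqrt\mu)$ is a Maxwellian for small $\lambda$, so $Q$ vanishes on it. Expanding to second order in $\lambda$ gives the classical identity $\Gamma(p,p)=-Lq$.

Put $w=r-q^\perp$. The equation for $f$ becomes
$$\mathsf Df=\varepsilon^{-1}Lw+\Gamma_1+S,\qquad\Gamma_1=\Gamma(p,r)+\Gamma(r,p)+\varepsilon\Gamma(r,r).\tag{6.4}$$
Here $P\Gamma_1=0$. Let $|\cdot|_{*'}$ be the norm dual to $|\cdot|_*$. By (2.11),
$$[\![\Gamma_1]\!]_{*'}\lesssim[\![f]\!]_0[\![r]\!]_*,\qquad[\![q]\!]_*\lesssim[\![p]\!]_0^2.$$
Both quantities are therefore $O(B)$ in $L^2_\sigma$.

Apply $\nabla^j$ to (6.4) and test with $\nabla^jf$. The term with $\Gamma_1$ carries a factor $\varepsilon$. The term with $S$ is $o(1)$, by (6.3) and the compact support of $\chi$. Using (2.9), we get for $j=0,1,2$
$$\|\nabla^jf(\sigma)\|_0^2+c\int\|\nabla^jr\|_*^2\le C\alpha^2+C\int\|\nabla^jq\|_*^2+o(1).\tag{6.5}$$

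For $j=0$ we can remove the term with $q$, by testing with $f-\varepsilon q$ instead. This is the second-order approximation of the entropy multiplier. Since $(f-\varepsilon q)^\perp=\varepsilon w$,
$$(\mathsf Df,f-\varepsilon q)=(Lw,w)+\varepsilon(\Gamma_1,w)+(S,f-\varepsilon q).$$
Since $q\,\mathsf Dp=\frac13\mathsf D(pq)$, the left side equals
$$\frac d{d\sigma}\Big[\tfrac12\|f\|_0^2-\tfrac\varepsilon3(p,q)-\varepsilon(f^\perp,q)\Big]+\varepsilon^2(r,\mathsf Dq).$$
Now $\mathsf Dq=p\,\mathsf Dp/\sqrt\mu$, and $\varepsilon\mathsf Dp=v\cdot\nabla p-P(v\cdot\nabla f)+\varepsilon PS$. Hence
$$\varepsilon^2\int|(r,\mathsf Dq)|\lesssim\varepsilon\int\|r\|_*[\![p]\!]_0\big(\|\nabla f\|_*+\|S\|_0\big)=o(1).$$
The cubic terms in the bracket are also $o(1)$. Therefore
$$\|f(\sigma)\|_0^2+c\int\|w\|_*^2\le C\alpha^2+o(1).\tag{6.6}$$

### Step 3: dissipation of the fluid part

We use a compensating matrix, as in Kawashima [Ka]. Let $\Pi$ be the orthogonal projection onto $\sqrt\mu$ times the polynomials of degree at most three. For $\omega\in\mathbb S^2$, let
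$$Z=\Pi(v\cdot\omega)\Pi=\sum_\lambda\lambda E_\lambda$$
be the spectral decomposition on the range of $\Pi$.

No eigenvector $e$ of $Z$ lies in the range of $P$, since it would satisfy $(v\cdot\omega-\lambda)e=0$. So the real skew matrix
$$K=\sum_{\lambda\ne\lambda'}(\lambda-\lambda')^{-1}E_\lambda(\Pi-P)E_{\lambda'}$$
satisfies
$$[K,Z]+(\Pi-P)=\sum_\lambda E_\lambda(\Pi-P)E_\lambda\ge c>0 .$$
By rotation invariance, the constants do not depend on $\omega$.

For a Fourier mode $\xi\ne0$, put $\omega=\xi/|\xi|$ and $z=\Pi\hat f(\xi)$. By (6.4),
$$\partial_\sigma z+i\varepsilon^{-1}|\xi|Zz=\Pi\big(\varepsilon^{-1}L\hat w+\hat\Gamma_1+\hat S\big)-i|\xi|\,\Pi(v\cdot\omega)(I-\Pi)\hat r.$$
Since $(\Pi-P)z=\varepsilon\Pi\hat r$, it follows that
$$\frac d{d\sigma}\big(\varepsilon|\xi|\langle-iKz,z\rangle\big)+c|\xi|^2|z|^2\le C|\hat w|_*^2+C\varepsilon^2\big(|\xi|^2|\hat r|_*^2+|\hat\Gamma_1|_{*'}^2+|\hat S|_0^2\big).$$
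Multiply by $|\xi|^{2j}$, sum over $\xi$, and integrate in time. For $j=0,1$ the boundary terms are $O(\varepsilon B)$, so
$$\int\|\nabla^{j+1}p\|_0^2\le C\int\|\nabla^jw\|_*^2+o(1).\tag{6.7}$$

### Step 4: closing the estimate

We identify $p$ with its five coefficients. By (6.6), (6.7) with $j=0$, and the bound on $\bar p$,
$$\sup\|f\|_0^2+\int\|p\|_{H^1}^2\le C\alpha^2+o(1).\tag{6.8}$$
Let $y=\|f\|_0^2+\|\nabla f\|_0^2$. Combining (6.8) with (6.5) and (6.7) for $j=1$ gives
$$y(\sigma)+c\int\|p\|_{H^2}^2\le C\alpha^2+o(1)+C\int\|p\|_{L^4}^2\|\nabla p\|_{L^4}^2.\tag{6.9}$$

In case (a), all functions are independent of $x_3$, by uniqueness. Ladyzhenskaya's inequality gives
$$C\|p\|_{L^4}^2\|\nabla p\|_{L^4}^2\le\tfrac c2\|p\|_{H^2}^2+C\|p\|_{L^2}^2\|p\|_{H^1}^2\,y .$$
By (6.8), the coefficient of $y$ has integral at most $C\alpha^4+o(1)$, so Gronwall's lemma applies.

In case (b), the last integrand in (6.9) is at most $Cy\|p\|_{H^2}^2$. If $\delta_0$ is small, it is absorbed by a continuity argument.

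In both cases we obtain $\int[\![p]\!]_0^2\le C(\alpha)+o(1)$. Summing (6.5) over $j$ gives
$$[\![f(\sigma)]\!]_0^2+c\int[\![r]\!]_*^2\le C\alpha^2+o(1)+C\int[\![p]\!]_0^2[\![f]\!]_0^2 .$$
Gronwall's lemma and (6.3) now prove (6.2).

Take $B=B_0+2$ and then $\varepsilon$ small. By continuity, (6.1) has a global solution with $\mathcal N(\infty)\le B$. Thus $[\![F-\mu]\!]_k=O(\varepsilon)$ for $t\ge1$. Lemma 3.3 applies on every bounded interval, with comparison function $H$ for $\tau\le\tau_0$ and $\mu$ afterwards. So the global solution is unique, nonnegative and classical.

Finally, $u=F-\mu$ satisfies $\int_1^\infty[\![u]\!]_{V_k}^2\,dt<\infty$. For fixed $\varepsilon$, (2.1) bounds both $\|u\|_8^2$ and its time derivative by $C[\![u]\!]_{W_8}^2$. Since $k\ge10$, this is at most $C[\![u]\!]_{V_k}^2$. Hence $\|u(t)\|_8\to0$. ∎
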